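\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\db}{\,\bar d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}

\title[Sharp Weyl asymptotics for the logarithmic Laplacian]{Sharp remainder and second term in the Weyl law\\ for the logarithmic Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $\frac12\log(-\Delta)$ with Dirichlet condition in an open set $\Omega\subset\R^d$, $d\ge2$, of finite measure. For every $\lambda$, the number of eigenvalues below $\lambda$ differs from its Weyl approximation by at most $C_d\Per(\Omega)e^{(d-1)\lambda}$. The exponent is optimal for every $\Omega$, and a remainder of this order occurs only if the perimeter is finite. For all such sets we find the second term of the Riesz means of every positive order. The method also removes the logarithm from Courant's remainder estimate for the Dirichlet Laplacian in Lipschitz domains.
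\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large eigenvalues of the logarithmic Laplacian, the operator with symbol $2\log|\xi|$, whose Dirichlet problem was introduced by Chen and Weth \cite{CW}. Let $\Omega\subset\R^d$, $d\ge2$, be a nonempty open set of finite measure, and extend functions in $L^2(\Omega)$ by zero. Write $\widehat\psi(\xi)=\int e^{-ix\xi}\psi(x)\,dx$ and $\bar d\xi=(2\pi)^{-d}d\xi$. As in Laptev and Weth \cite{LW}, we normalise the operator by taking the form
$$
(\psi,\psi)_{log}=\int_{\R^d}\log|\xi|\,|\widehat\psi(\xi)|^2\db\xi .
$$
Its domain $\HH(\Omega)$ consists of all $\psi\in L^2(\Omega)$ with $\int\log(e+|\xi|)|\widehat\psi|^2d\xi<\infty$. The associated operator $\mathcal H$ is bounded below and has discrete spectrum $\lambda_1\le\lambda_2\le\dots$, see \cite[Section 2]{LW}. With $B_d$ the unit ball, put
$$
N(\lambda)=\#\{j:\lambda_j<\lambda\},\qquad W(\lambda)=(2\pi)^{-d}|B_d|\,|\Omega|\,e^{d\lambda}.
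$$
Laptev and Weth proved that $N(\lambda)\sim W(\lambda)$ and that $\sum_j(\lambda-\lambda_j)_+\le W(\lambda)/d$. For bounded Lipschitz sets they gave a matching lower bound for this sum, with error $O(e^{(d-\tau)\lambda})$ for each $\tau<1$. Further bounds for eigenvalue sums are due to Chen and V\'eron \cite{CV}.

Section \ref{s:prel} collects preliminaries. The domain used in \cite{LW} is the closure $\HH_0(\Omega)$ of $C_c^\infty(\Omega)$ in $\HH(\Omega)$. We check that the two spaces agree whenever $\partial\Omega$ has finite $(d-1)$-dimensional Hausdorff measure.

In Section \ref{s:smooth} we prove the basic counting estimate, for smooth compactly supported symbols. We replace $1_\Omega$ by a complex function varying on a scale $r$, and follow a Fredholm determinant as $r$ runs from $1$ to $\infty$. Each dyadic scale costs $r^{-1}$ times the perimeter, so the errors can be summed. The tools are classical: mollification of rough coefficients (cf.\ \cite{BI}), multiple resolvent bounds of the type in \cite{JMP}, and a form of Pleijel's inequality \cite{Pl}.

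Sections \ref{s:up} and \ref{s:low} pass to the symbol $\log|\xi|$. In Section \ref{s:weyl} we deduce our main result, Theorem \ref{t:main}, which gives
\begin{equation}\label{main}
|N(\lambda)-W(\lambda)|\le C_d\,\Per(\Omega)\,e^{(d-1)\lambda}\qquad\text{for all }\lambda\in\R .
\end{equation}
Here $\Per$ is De Giorgi's perimeter, and no regularity is assumed. For smooth boundaries, a remainder of this order with a constant depending on $\Omega$ can be obtained from Dirichlet--Neumann bracketing (see \cite{KW} and the references there) and Seeley's theorem \cite{Se}. For Lipschitz boundaries that route loses a factor $\lambda$, because the estimates for the Laplacian that we know of contain a logarithm \cite{Co,NS,JL}. Corollary \ref{c:lap} removes this logarithm in the Dirichlet case. For bounded simply connected planar domains, the upper bound in that corollary is weaker than P\'olya's inequality, recently proved by Tang and Wang \cite{TW}.

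In Section \ref{s:two} we obtain two-term asymptotics for $\sum_j(\lambda-\lambda_j)_+^\gamma$, for all $\gamma>0$ and all sets of finite perimeter, with an explicit constant. We also show that finite perimeter is necessary for the order in \eqref{main}. The closest results are those of Frank and Geisinger \cite{FG} (fractional Laplacian, $\gamma=1$, $C^{1,\alpha}$ boundary) and of Frank and Larson \cite{FL} (Laplacian, $\gamma>0$, Lipschitz boundary). Our computation follows Kac \cite{Kac} and Widom \cite{Wi}.

We do not prove a two-term formula for $N(\lambda)$ itself. For the Laplacian and its fractional powers in general smooth domains, such a formula is known only under a condition on periodic billiard trajectories \cite{Iv,Iv2}.

\section{Preliminaries and basic properties of the form domain}\label{s:prel}

Scalar products are antilinear in the first entry, and $\la x\ra=(1+|x|^2)^{1/2}$. A function $\chi(\xi)$ and the Fourier multiplier it defines are denoted by the same letter; its convolution kernel is $\check\chi$. The Hilbert--Schmidt and trace norms are $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\rm tr}$. We shall use that
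\begin{equation}\label{codim}
\|Y\psi\|\le\tfrac12\|\psi\|\quad\text{on a subspace of codimension at most }4\|Y\|_{\HS}^2 .
\end{equation}

Define
$$
\omega_\Omega(z)=|\Omega\setminus(\Omega+z)|,\qquad \omega^*(\Omega)=\sup_{|z|<1}\omega_\Omega(z),\qquad \sigma(\Omega)=\int_{|z|<1}\frac{\omega_\Omega(z)}{|z|^d}\,dz .
$$
The function $\omega_\Omega(z)=\frac12\|1_\Omega(\cdot-z)-1_\Omega\|_1$ is even and subadditive. Hence
\begin{equation}\label{omega}
\omega_\Omega(z)\le(1+|z|)\,\omega^*(\Omega),\qquad \omega^*(\Omega)\le C\sigma(\Omega),\qquad \omega_\Omega(z)\le\tfrac12|z|\Per(\Omega).
\end{equation}
For the second bound, average $\omega_\Omega(z)\le\omega_\Omega(y)+\omega_\Omega(z-y)$ over $|y-z/2|<1/2$. The third is the usual translation estimate in $BV$. A change of variables gives
\begin{equation}\label{scale}
\lambda_j(\mu\Omega)=\lambda_j(\Omega)-\log\mu,\qquad\omega_{\mu\Omega}(z)=\mu^d\omega_\Omega(z/\mu).
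\end{equation}

Fix $\theta(x)=c\la x\ra^{-d-2}$ with $\int\theta=1$, and let $\theta_r=r^{-d}\theta(\cdot/r)$. A function $q\ge0$ is called \emph{temperate} if $q(x)\le C\la x-y\ra^{d+2}q(y)$ for all $x,y$. If $h\ge0$, then $\theta_r*h$ is temperate, uniformly in $h$ and $r\ge1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{band}
|\chi\psi|^2\le C_\chi\,\theta*|\psi|^2\qquad\text{for }\chi\in C_c^\infty(\R^d).
\end{equation}

The identity $\log(1+|\xi|^2)=\int_0^\infty(1-e^{-t|\xi|^2})e^{-t}dt/t$ shows that
\begin{equation}\label{levy}
\tfrac12\log(1+|\xi|^2)=\int(1-\cos z\xi)J_0(z)\,dz,\qquad 0<J_0(z)\le C|z|^{-d}e^{-|z|/2}.
\end{equation}
Thus $\|\psi\|^2+\iint J_0(x-y)|\psi(x)-\psi(y)|^2dxdy$ is equivalent to the squared norm of $\HH(\Omega)$.

\begin{lem}
If $\partial\Omega$ has finite $(d-1)$-dimensional Hausdorff measure, then $\HH_0(\Omega)=\HH(\Omega)$.
\end{lem}

\begin{proof}
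By truncation and smooth cut-off, it suffices to approximate a bounded $\psi\in\HH(\Omega)$ with compact support $K\subset\R^d$. Cover $K\cap\partial\Omega$ by finitely many open balls with radii $r_i<\eps$ and $\sum r_i^{d-1}\le C$, and let $O$ be their union. Then $\omega_O(z)\le C\min(\eps,|z|)$. Since
$$
|(1_O\psi)(x)-(1_O\psi)(y)|\le1_O(x)|\psi(x)-\psi(y)|+\|\psi\|_\infty|1_O(x)-1_O(y)|,
$$
we have $1_O\psi\to0$ in $\HH(\Omega)$ as $\eps\to0$. The function $\psi-1_O\psi$ has compact support in $\Omega$ and can be mollified.
\end{proof}

\section{A counting estimate for smooth symbols}\label{s:smooth}

In this section $\kappa\in C_c^\infty(\R^d)$ is a real symbol such that $k=\kappa^2$ satisfies $\nabla k\neq0$ on $\{k=1\}$. Constants depend only on $d$ and $\kappa$. For $v\in L^1(\R^d)$ let
$$
T(v)=\kappa v\kappa=\int v(x)\,|\kappa_x\ra\la\kappa_x|\,dx,\qquad\kappa_x=\check\kappa(\cdot-x),
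$$
so that $\|T(v)\|_{\rm tr}\le C\|v\|_1$. For real $v$, let $n(v)$ be the number of eigenvalues of $T(v)$ larger than $1$.

\begin{thm}\label{t:smooth}
For every real $v\in L^1(\R^d)$,
$$
\bigl|n(v)-(2\pi)^{-d}|\{k>1\}|\,|\Omega|\bigr|\le C\bigl(\omega^*(\Omega)+\|v-1_\Omega\|_1\bigr).
$$
\end{thm}

If $\zeta\in L^1$ and $\im\zeta>0$ everywhere, then $1-T(\zeta)$ is invertible. Indeed, $T(\zeta)$ is compact, and $T(\zeta)\phi=\phi$ forces $\int\im\zeta\,|\kappa\phi|^2=0$, hence $\phi=0$. On the convex set formed by these $\zeta$ and $0$, we take the continuous branch of $\log\det(1-T(\zeta))$ that vanishes at $0$. Put
$$
G_\zeta=\kappa(1-T(\zeta))^{-1}\kappa,\qquad g(z)=\int\frac{k}{1-zk}\db\xi\quad(\im z>0).
$$
The kernel of $G_\zeta$ is continuous, and $\Tr[(1-T(\zeta))^{-1}T(h)]=\int h(x)G_\zeta(x,x)\,dx$ for $h\in L^1$.

Given a function $0\le f\le1$ with $0<\|f\|_1<\infty$, and $r\ge1$, we set
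$$
u_r=\theta_r*f,\qquad \zeta_r=Z(u_r),\qquad q_r=\im\zeta_r,\qquad\text{where } Z(u)=\tfrac12(1-e^{-i\pi u}).
$$
The curve $Z$ is the upper half circle from $0$ to $1$, and $q_r$ is comparable to $\min(u_r,1-u_r)$. Since $1-u_r=\theta_r*(1-f)$, the function $q_r$ is temperate. Moreover, $|\nabla\theta|+|\nabla^2\theta|+|x\cdot\nabla\theta|\le C\theta$. Applying this to both $f$ and $1-f$ gives
\begin{equation}\label{der}
r|\nabla\zeta_r|+r^2|\nabla^2\zeta_r|+r|\partial_r\zeta_r|\le Cq_r .
\end{equation}

\begin{prop}\label{p:key}
The function $g(Z(u))$ is bounded on $(0,1)$. Uniformly in $f$ and $r\ge1$,
$$
\int q_r(x)\,\bigl|G_{\zeta_r}(x,x)-g(\zeta_r(x))\bigr|\,dx\le Cr^{-2}\|q_r\|_1 .
$$
\end{prop}

\begin{proof}
Write $\zeta,q$ for $\zeta_r,q_r$. Let $z=\zeta+i\eps$ and $G=\kappa(1-\kappa z\kappa)^{-1}\kappa$. As $\eps\downarrow0$, the inverse converges in norm to $(1-T(\zeta))^{-1}$. By Fatou's lemma it is enough to prove the estimate for $G(x,x)-g(z(x))$, uniformly in small $\eps$.

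\emph{Step 1: model operators.} Cover $\operatorname{supp}k$ by finitely many balls $O_j$, each so small that one of the following holds with some $c>0$.
\begin{itemize}
\item[(i)] On $O_j$, $k$ coincides with a symbol $k_j$ such that $0\le k_j\le1-c$.
\item[(ii)] On $O_j$, $1/k$ coincides with a real symbol $b_j$ such that $|b_j-\frac12|\le\frac12-c$.
\item[(iii)] On $O_j$, $1/k$ coincides with a real symbol $b_j$, affine up to a $C_c^\infty$ term, such that $e_j\cdot\nabla b_j\ge c$ on $\R^d$ for a unit vector $e_j$.
\end{itemize}
These cases cover the points where $k<1$, $k>1$ and $k=1$, respectively. In the last case, glue $1/k$ to its linearisation. Choose real $\chi_j,\tilde\chi_j\in C_c^\infty(O_j)$ with $\sum\chi_j=1$ on $\operatorname{supp}k$ and $\tilde\chi_j=1$ near $\operatorname{supp}\chi_j$.

Let $G_j=k_j^{1/2}(1-k_j^{1/2}zk_j^{1/2})^{-1}k_j^{1/2}$ in case (i), and $G_j=(b_j-z)^{-1}$ otherwise. In cases (i) and (ii), $\|G_j\|\le C$ by a Neumann series, because $|\zeta|\le1$ and $|\zeta-\frac12|=\frac12$. In case (iii) we have the weighted bounds of Lemma \ref{l:res} in the Appendix. Taking imaginary parts shows that, for $X=G$ and for $X=G_j$,
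\begin{equation}\label{diss}
\|q^{1/2}XF\|^2\le|\la F,XF\ra|,\qquad\text{and hence}\qquad\|q^{1/2}Xq^{1/2}\|\le1 .
\end{equation}
Multiplying $G=k(1+zG)$, and the corresponding equation for $G_j$, by $\chi\in C_c^\infty(O_j)$ gives
\begin{equation}\label{inter}
\chi X=G_j\chi+G_j[\chi,\zeta]X,\qquad X\in\{G,G_j\}.
\end{equation}

\emph{Step 2: comparison in trace norm.} Write $S\in\mathcal K(p)$ if the kernel of $S$ satisfies $|S(x,y)|\le C_l\,p(y)\la x-y\ra^{-l}$ for all $l$. For the columns $S_y=S(\cdot,y)$ of an operator $S\in\mathcal K(q^{1/2})$, \eqref{diss} and Step 1 give
$$
\|q^{1/2}G_jS_y\|^2\le|\la S_y,G_jS_y\ra|\le C\|\la\cdot-y\ra S_y\|^2\le Cq(y).
$$
Therefore
\begin{equation}\label{hs}
\|q^{1/2}G_jS\|_{\HS}^2\le C\|q\|_1\qquad\text{for }S\in\mathcal K(q^{1/2}).
\end{equation}
Let $C_j=[\chi_j,\zeta]$ and $\tilde C_j=[\tilde\chi_j,\zeta]$. Taylor's formula, \eqref{der} and temperateness imply
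$$
C_j,\ \tilde C_j\in\mathcal K(q/r),\qquad C_j(1-\tilde\chi_j)\in\mathcal K(q/r^2).
$$
For the last assertion, note that the first-order term of $C_j$ is $-i\nabla\zeta\cdot\nabla\chi_j$, which vanishes when composed on the right with $1-\tilde\chi_j$.

By \eqref{inter}, $G=\sum_j(G_j\chi_j+G_jC_jG)$. Together with \eqref{diss} and \eqref{hs}, this yields $\|q^{1/2}Gq^{1/2}\|_{\HS}^2\le C\|q\|_1$. Also by \eqref{inter},
$$
E_j:=\chi_jG-\chi_jG_j\tilde\chi_j=G_jC_j(1-\tilde\chi_j)G+G_jC_jG_j\tilde C_jG .
$$
Consequently,
\begin{align*}
\|q^{1/2}E_jq^{1/2}\|_{\rm tr}&\le\|q^{1/2}G_jC_j(1-\tilde\chi_j)q^{-1/2}\|_{\HS}\,\|q^{1/2}Gq^{1/2}\|_{\HS}\\
&\quad+\|q^{1/2}G_jC_jq^{-1/2}\|_{\HS}\,\|q^{1/2}G_j\tilde C_jq^{-1/2}\|_{\HS}\,\|q^{1/2}Gq^{1/2}\|\\
&\le Cr^{-2}\|q\|_1 .
\end{align*}
The operator $E_j$ is bounded and has compactly supported multipliers on both sides. Thus $\Tr(hq^{1/2}E_jq^{1/2})=\int hq\,E_j(x,x)\,dx$ for bounded $h$, and we obtain
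\begin{equation}\label{Ej}
\int q(x)|E_j(x,x)|\,dx\le Cr^{-2}\|q\|_1 .
\end{equation}

\emph{Step 3: the diagonal of the models.} We claim that, for every $x$,
\begin{equation}\label{diag}
\Bigl|\sum_j(\chi_jG_j\tilde\chi_j)(x,x)-g(z(x))\Bigr|\le Cr^{-2}.
\end{equation}
By translation we may take $x=0$. Let $R_j$ be the operator $G_j$ with $z$ replaced by the constant $z(0)$. On $O_j$ its symbol is $\rho=k/(1-z(0)k)$. With $\delta=\zeta-\zeta(0)$ we have
$$
(\chi_jG_j\tilde\chi_j)(0,0)=\la\check\chi_j,(R_j+R_j\delta R_j+R_j\delta G_j\delta R_j)\check{\tilde\chi}_j\ra .
$$
The first terms are uniformly bounded by Step 1 and add up to $g(z(0))$. This proves that $g\circ Z$ is bounded.

By \eqref{der}, there are uniformly bounded functions $h_l,h$ such that
$$
\delta(y)=r^{-1}\sum_ly_lh_l(y)=\nabla\zeta(0)\cdot y+r^{-2}|y|^2h(y).
$$
Insert the second expression in $R_j\delta R_j$. The linear part contributes $i\nabla\zeta(0)\cdot\int\chi_j\rho\nabla\rho\db\xi$. The sum of these over $j$ vanishes, since $\int\rho\nabla\rho\,d\xi=0$. What remains is $r^{-2}$ times a finite sum of terms
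$$
\la y_lR_j^*\check\chi_j,\;X\,y_{l'}R_j\check{\tilde\chi}_j\ra,\qquad X=h\quad\text{or}\quad X=h_lG_jh_{l'} .
$$
In cases (i) and (ii) these are bounded, because $\rho$ and $\nabla\rho$ are bounded on the support of $\tilde\chi_j$. In case (iii), differentiation of the symbols gives
$$
y_{l'}R_j\check{\tilde\chi}_j=R_js_1+R_j^2s_2,\qquad y_lR_j^*\check\chi_j=R_j^*s_3+(R_j^*)^2s_4
$$
with fixed Schwartz functions $s_i$. Each term is then a sum of matrix elements, between Schwartz functions, of products of at most five resolvents $R_j,G_j$ and bounded functions. Lemma \ref{l:res} bounds these. This proves \eqref{diag}, and the proposition follows from \eqref{Ej} and \eqref{diag}.
\end{proof}

The next lemma returns from determinants to counting functions.

\begin{lem}\label{l:pl}
Let $\zeta=v_0+iq\in L^1$ with $v_0$ real and $q>0$. For each $t\in\R$,
$$
\Bigl|n(v_0+tq)+\frac1\pi\im\log\det(1-T(\zeta))\Bigr|\le C_t\Bigl|\int q(x)G_\zeta(x,x)\,dx\Bigr| .
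$$
\end{lem}

\begin{proof}
Put $A=T(v_0)$ and $B=T(q)$. Compress both to increasing finite-dimensional subspaces with dense union in $(\ker\kappa)^\perp$. The compressions converge in trace norm, and the counting functions converge by the min-max principle. We may therefore assume that $A$ and $B$ are matrices with $B>0$.

Let $t_l$ be the eigenvalues of $B^{-1/2}(1-A)B^{-1/2}$. The counting function equals $\#\{l:t_l<t\}$. The integral on the right is replaced by $\Tr[(1-A-iB)^{-1}B]=\sum(t_l+i)/(1+t_l^2)$. Moreover,
$$
-\im\log\det(1-A-iB)=\sum_l\operatorname{arccot}t_l,\qquad\operatorname{arccot}\in(0,\pi).
$$
The branch is identified by scaling $(A,B)$ to zero, which sends all $t_l$ to $+\infty$. It remains to sum the elementary inequality
$$
\Bigl|\pi1_{\{s<t\}}-\operatorname{arccot}s+\frac{s}{1+s^2}\Bigr|\le\frac{C_t}{1+s^2}
$$
over $s=t_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
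Let $\mathcal P=\omega^*(\Omega)+\|v-1_\Omega\|_1$, and choose
$$
\delta=\theta*|v-1_\Omega|,\qquad f=\bigl|1_\Omega-\min(\delta,\tfrac12)\bigr| .
$$
By \eqref{omega},
\begin{equation}\label{qr}
\|q_r\|_1\le C\|u_r-1_\Omega\|_1\le C\|\delta\|_1+C\int\theta_r\,\omega_\Omega\,dz\le Cr\mathcal P .
\end{equation}
Consider
$$
\Phi(r)=\log\det(1-T(\zeta_r))-\iint\log\bigl(1-\zeta_r(x)k(\xi)\bigr)\,dx\db\xi .
$$
As $r\to\infty$, $\zeta_r$ tends to zero uniformly and stays bounded in $L^1$. Both terms of $\Phi(r)$ then equal $-\Tr T(\zeta_r)+O(\|\zeta_r\|_\infty\|\zeta_r\|_1)$, so $\Phi(r)\to0$. By \eqref{der}, Proposition \ref{p:key} and \eqref{qr},
$$
|\Phi'(r)|=\Bigl|\int\partial_r\zeta_r\,\bigl(G_{\zeta_r}(x,x)-g(\zeta_r)\bigr)dx\Bigr|\le Cr^{-2}\mathcal P .
$$
Hence $|\Phi(1)|\le C\mathcal P$.

From now on $r=1$, and we write $u=u_1$ and $\zeta_1=v_0+iq$. The function $F(s)=-\pi^{-1}\im\int\log(1-Z(s)k)\db\xi$ is Lipschitz on $(0,1)$, because $g\circ Z$ is bounded. Its limits at $0$ and $1$ are $0$ and $w_k=(2\pi)^{-d}|\{k>1\}|$. By \eqref{qr}, $\int F(u)\,dx$ differs from $w_k|\Omega|$ by at most $C\mathcal P$. Proposition \ref{p:key} also gives $|\int q\,G_{\zeta_1}(x,x)dx|\le C\mathcal P$. Thus Lemma \ref{l:pl} yields
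\begin{equation}\label{nt}
\bigl|n(v_0+tq)-w_k|\Omega|\bigr|\le C_t\mathcal P .
\end{equation}

It remains to compare $v$ with $v_0=\sin^2(\pi u/2)$. We have $1_\Omega\le2f$, $1_{\Omega^c}\le2(1-f)$ and $\theta*\theta\le C\theta$. It follows that $\theta*|1_\Omega-v_0|$ is bounded both by $Cu$ and by $C(1-u)$, and hence by $Cq$. Since $\min(f,1-f)=\min(\delta,\frac12)$ and $\delta$ is temperate, we also have $\min(\delta,1)\le Cq$.

Let $\psi=\kappa\phi$, and take $\chi\in C_c^\infty$ equal to $1$ on $\operatorname{supp}\kappa$. Then $\psi=\chi\psi$, and \eqref{band} gives
$$
\int|v-v_0||\psi|^2\le C\int q|\psi|^2+C\|Yq^{1/2}\psi\|^2,\qquad Y=1_{\{\delta>1\}}\delta^{1/2}\chi\,q^{-1/2}.
$$
Since $q$ is temperate and $q\ge c$ on $\{\delta>1\}$, we have $\|Y\|_{\HS}^2\le C\|\delta\|_1\le C\mathcal P$. By \eqref{codim}, $|\la\phi,T(v-v_0)\phi\ra|\le C\la\phi,T(q)\phi\ra$ on a subspace of codimension at most $C\mathcal P$. Therefore
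$$
n(v_0-Cq)-C\mathcal P\le n(v)\le n(v_0+Cq)+C\mathcal P,
$$
and \eqref{nt} completes the proof.
\end{proof}

\section{An upper bound for the counting function}\label{s:up}

By \eqref{scale} it suffices to work at $\lambda=0$. Here the difficulty is the singularity of the symbol at $\xi=0$.

\begin{prop}\label{p:up}
We have $N(0)\le W(0)+C_d\,\omega^*(\Omega)$.
\end{prop}

\begin{proof}
Choose a radial $\kappa$ such that $k=\kappa^2$ satisfies $k>1$ for $|\xi|<1$, $k<1$ for $|\xi|>1$, and $k\ge1-\log|\xi|$ for $|\xi|\ge\frac14$, with equality near $|\xi|=1$. Let $a=1-k$ and $\ell=1_{\{|\xi|<1/4\}}\,|\log|\xi||^{1/2}$. Then $\log|\xi|\ge a-\ell^2$. Hence $N(0)$ is at most the negative index of the bounded form
$$
Q[\psi]=\la\psi,a\psi\ra-\|\ell\psi\|^2,\qquad\psi\in L^2(\Omega).
$$

Let $P=1_\Omega$ and $P^\perp=1-P$. Take a symbol $\chi\in C_c^\infty(B_d)$ with $0\le\chi\le1$ and $\chi=1$ on $\operatorname{supp}\ell$. The operator $S=1-P\chi P$ is invertible on $L^2(\Omega)$. Indeed, $P\chi P$ is compact, and $S\psi=0$ forces $\widehat\psi$ to have compact support. Then $\psi$ is real analytic and vanishes on $\Omega^c$, so $\psi=0$. Thus $Q[S\,\cdot\,]$ has the same index as $Q$.

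Write $S\psi=(1-\chi)\psi+P^\perp\chi\psi$. We have $(1-\chi)^2a\ge a$ and $\ell(1-\chi)=0$, and the symbol $\chi_1=a(1-\chi)-1$ belongs to $C_c^\infty$. Expanding the form and using $P^\perp\psi=0$, we get
$$
Q[S\psi]\ge\la\psi,a\psi\ra-\|X_1\psi\|^2-\|X_2\psi\|^2,
$$
where $X_1\psi=C(P^\perp\chi\psi,P^\perp\chi_1\psi)$ and $X_2\psi=\ell P^\perp\chi\psi$.

Put $u=\theta*1_{\Omega^c}$, so that $\int_\Omega u=\int\theta\,\omega_\Omega\le C\omega^*(\Omega)$. By \eqref{band} and the decay of the kernels, with some $C_1\ge1$,
$$
\|X_1\psi\|^2\le C_1\int u|\psi|^2,\qquad\|X_1\|_{\HS}^2\le C\int_\Omega u .
$$
Since $\ell\in L^2(\R^d)$, we also have
$$
\|X_2u^{-1/2}\|_{\HS}^2\le C\int_\Omega u(y)^{-1}\|1_{\Omega^c}\check\chi(\cdot-y)\|_1^2\,dy\le C\int_\Omega u .
$$
Let $w=\min(\frac12,4C_1u)$. Splitting $\Omega$ according to whether $w<\frac12$, we write $(X_1,X_2)w^{-1/2}$ as an operator of norm at most $\frac12$ plus one of squared Hilbert--Schmidt norm at most $C\omega^*(\Omega)$. By \eqref{codim},
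$$
Q[S\psi]\ge\int(1-w)|\psi|^2-\|\kappa\psi\|^2
$$
on a subspace of codimension at most $C\omega^*(\Omega)$. By the Birman--Schwinger principle, the form on the right has negative index $n(v)$ with $v=1_\Omega/(1-w)$. As $\|v-1_\Omega\|_1\le C\omega^*(\Omega)$, Theorem \ref{t:smooth} gives the assertion.
\end{proof}

\section{A lower bound for the counting function}\label{s:low}

The same trial functions serve for $\mathcal H$ and for the Dirichlet Laplacian. Let $N_\Delta(E)$ be the number of eigenvalues of the latter below $E$, and let $\Omega^t=\{x\in\Omega:\dist(x,\partial\Omega)<t\}$.

\begin{prop}\label{p:low}
We have $N(0)\ge W(0)-C_d\,\sigma(\Omega)$ and $N_\Delta(1)\ge W(0)-C_d|\Omega^1|$.
\end{prop}

\begin{proof}
For the first bound we may assume $\sigma(\Omega)<\infty$, and we set
$$
a=\log|\xi|,\qquad m_0=\tfrac12\log(1+|\xi|^2),\qquad\vartheta=1_\Omega,\qquad\alpha=0 .
$$
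For the second we set
$$
a=\alpha(|\xi|^2-1),\qquad m_0=\alpha|\xi|^2,\qquad\vartheta=\min(1,\dist(\cdot,\Omega^c)),\qquad\alpha=\tfrac1{10}.
$$
Choose a radial $\kappa$ supported in $\{|\xi|\le2\}$ such that $k>1$ in $B_d$ and $k\le1-a$ for $|\xi|\le2$, with equality near $|\xi|=1$. Let $m=(1-\chi)m_0$, where $0\le\chi\le1$ is smooth and radial, equals $1$ for $|\xi|\le2$ and vanishes for $|\xi|\ge e$. Then $a\le1-k+m$ and $m\kappa=0$. By \eqref{levy},
$$
m=\alpha|\xi|^2+\int(1-\cos z\xi)J(z)\,dz,
$$
where $J$ is $J_0$ plus a Schwartz function in the first case, and a Schwartz function in the second.

Let $\psi=\kappa\phi$ with $\phi\in L^2(\R^d)$. This is a bounded Lipschitz function in $H^1(\R^d)$, so $\vartheta\psi$ lies in $\HH(\Omega)$ in the first case and in $H_0^1(\Omega)$ in the second. Since $m\psi=0$, the IMS localisation identity reads
$$
\la\vartheta\psi,m\vartheta\psi\ra=\alpha\int|\nabla\vartheta|^2|\psi|^2+\frac12\iint J(x-y)(\vartheta(x)-\vartheta(y))^2\re\bigl(\overline{\psi(x)}\psi(y)\bigr)dxdy,
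$$
the first term being absent when $\alpha=0$. The right side is at most $\int p|\psi|^2$, where
$$
p(x)=\alpha|\nabla\vartheta(x)|^2+\frac12\int|J(x-y)|(\vartheta(x)-\vartheta(y))^2dy .
$$
Moreover, $\|\kappa\vartheta\psi\|^2\ge2\re\la\phi,\kappa\vartheta\psi\ra-\|\phi\|^2=2\int\vartheta|\psi|^2-\|\phi\|^2$, and $\vartheta^2\le\vartheta$. Therefore
$$
\la\vartheta\psi,a\vartheta\psi\ra\le\|\phi\|^2-\la\phi,T(\vartheta-p)\phi\ra .
$$
So the form of $a$ has negative index at least $n(\vartheta-p)$.

In the first case $\|p\|_1=\int|J|\omega_\Omega\le C\sigma(\Omega)$ and $\omega^*(\Omega)\le C\sigma(\Omega)$. In the second, $\|p\|_1\le C\|\nabla\vartheta\|^2\le C|\Omega^1|$, while $\|\vartheta-1_\Omega\|_1$ and $\omega^*(\Omega)$ are at most $|\Omega^1|$. Theorem \ref{t:smooth} now gives both bounds.
\end{proof}

\section{Weyl asymptotics with sharp remainder}\label{s:weyl}

Apply Propositions \ref{p:up} and \ref{p:low} to $e^\lambda\Omega$, and use \eqref{omega} and \eqref{scale}. This proves the main result.

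\begin{thm}\label{t:main}
For every open set $\Omega\subset\R^d$ of finite measure and every $\lambda\in\R$,
$$
-C_d\int_{|z|<e^{-\lambda}}\frac{\omega_\Omega(z)}{|z|^d}\,dz\le e^{-d\lambda}\bigl(N(\lambda)-W(\lambda)\bigr)\le C_d\sup_{|z|<e^{-\lambda}}\omega_\Omega(z).
$$
In particular, $|N(\lambda)-W(\lambda)|\le C_d\Per(\Omega)e^{(d-1)\lambda}$.
\end{thm}

Integration in $\lambda$ gives
$$
\sum_j(\lambda-\lambda_j)_+\ge\frac{W(\lambda)}d-C_d\Per(\Omega)e^{(d-1)\lambda}\qquad\text{for all }\lambda\in\R .
$$
This reaches the endpoint $\tau=1$ excluded in \cite[Theorem 7.1]{LW}.

\begin{cor}\label{c:lap}
For every open set $\Omega\subset\R^d$ of finite measure and every $\mu>0$,
$$
-C_d\,\mu^d|\Omega^{1/\mu}|\le N_\Delta(\mu^2)-W(\log\mu)\le C_d\min\bigl\{\mu^d|\Omega^{1/\mu}|,\ \mu^{d-1}\Per(\Omega)\bigr\}.
$$
In particular, the remainder is $O(\mu^{d-1})$ for bounded Lipschitz sets. The same bounds hold with $N_\Delta(\mu^2)$ replaced by $N_0(\log\mu)$, where $N_0$ is the counting function of the form $(\cdot,\cdot)_{log}$ on $\HH_0(\Omega)$.
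\end{cor}

\begin{proof}
Jensen's inequality gives $(\psi,\psi)_{log}\le\log\|\nabla\psi\|$ for normalised $\psi\in H_0^1(\Omega)\subset\HH_0(\Omega)$. Hence $N_\Delta(\mu^2)\le N_0(\log\mu)\le N(\log\mu)$. The upper bound follows from Theorem \ref{t:main}, since $\omega_\Omega(z)\le|\Omega^t|$ for $|z|<t$. The lower bound is Proposition \ref{p:low} applied to $\mu\Omega$.
\end{proof}

\section{The second term}\label{s:two}

Define
$$
\beta_d=\frac{|B_{d-1}|}{4(2\pi)^d}\,I_d,\qquad I_d=\int_0^{d-1}\frac{\Gamma(\frac{1+s}2)\,\Gamma(\frac{d-s}2)}{\Gamma(\frac{2+s}2)\,\Gamma(\frac{d+1-s}2)}\,ds .
$$

\begin{thm}\label{t:two}
Let $\Omega\subset\R^d$ be an open set of finite measure.
\begin{itemize}
\item[(a)] If $\Per(\Omega)<\infty$, then for every $\gamma>0$, as $\lambda\to\infty$,
$$
\sum_j(\lambda-\lambda_j)_+^\gamma=\Gamma(\gamma+1)\Bigl[\frac{W(\lambda)}{d^\gamma}-\frac{\beta_d\Per(\Omega)}{(d-1)^\gamma}\,e^{(d-1)\lambda}\Bigr]+o(e^{(d-1)\lambda}).
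$$
\item[(b)] $N(\lambda)-W(\lambda)=O(e^{(d-1)\lambda})$ as $\lambda\to\infty$ if and only if $\Per(\Omega)<\infty$. This difference is never $o(e^{(d-1)\lambda})$.
\end{itemize}
\end{thm}

Below, $\mu=e^\lambda$ and $P=1_{\mu\Omega}$. Until the proof of (b) we assume $\Per(\Omega)<\infty$, and constants may depend on $\Omega$. For a radial symbol $a$, Widom's coefficient is
\begin{gather*}
\mathcal B(a;f)=\frac1{2(2\pi)^{d+1}}\int_{\R^{d-1}}\iint_{\R^2}\frac{U_f(a(\xi',s),a(\xi',t))}{(s-t)^2}\,ds\,dt\,d\xi',\\
U_f(x,y)=\int_0^1\frac{(1-\tau)f(x)+\tau f(y)-f((1-\tau)x+\tau y)}{\tau(1-\tau)}\,d\tau .
\end{gather*}
The following formula is classical for regular sets, see \cite{Wi,So}.

\begin{lem}\label{l:widom}
Let $k\in C_c^\infty(\R^d)$ be real and radial, and let $f\in C^2(\R)$ with $f(0)=0$. Then
$$
\lim_{\mu\to\infty}\mu^{1-d}\Tr\bigl(Pf(k)P-f(PkP)\bigr)=\Per(\Omega)\,\mathcal B(k;f).
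$$
\end{lem}

\begin{proof}
Taylor's formula in an eigenbasis of $PkP$ bounds the modulus of the trace by $\frac12\sup|f''|\,\|(1-P)kP\|_{\HS}^2$, as in \cite{LS}. Here
\begin{equation}\label{hankel}
\|(1-P)kP\|_{\HS}^2=\int|\check k|^2\,\omega_{\mu\Omega}\,dz\le C\mu^{d-1}.
\end{equation}
Also $|U_f(x,y)|\le\frac12\sup|f''|\,(x-y)^2$. The suprema may be taken over the range of $k$, so by approximation it suffices to treat $f(x)=x^n$, $n\ge2$. The trace then equals
$$
\int_{z_1+\dots+z_n=0}\check k(z_1)\cdots\check k(z_n)\,\bigl|\{x\in\mu\Omega:\ x+s_j\notin\mu\Omega\text{ for some }j\}\bigr|\,dz_1\cdots dz_{n-1},
$$
where $s_j=z_1+\dots+z_j$.

Kiderlen and Rataj \cite[Theorem 1.1]{KR} proved that, for a set $A$ of finite perimeter with outer normal $\nu$ and a finite nonempty set $Q$,
$$
\lim_{h\downarrow0}h^{-1}|(A+hQ)\setminus A|=\int_{\partial^*A}\max_{y\in Q}\,(y\cdot\nu)_+\,dS .
$$
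Apply this to $A=\Omega^c$. The measure in the integrand, divided by $\mu^{d-1}$, tends to $\int_{\partial^*\Omega}\max_j(s_j\cdot\nu)_+dS$. It is dominated by $C\sum|s_j|$, by \eqref{omega}. Kac's identity \cite{Kac} says that $\max_j(s_j\cdot\nu)_+$ and $\sum_jj^{-1}(s_j\cdot\nu)_+$ have the same average over permutations of $z_1,\dots,z_n$. Since $k$ is radial, the limit is therefore
$$
\frac{\Per(\Omega)}4\sum_{j=1}^{n-1}\frac{n}{j(n-j)}\int|x_d|\,(k^j)^\vee(x)\,(k^{n-j})^\vee(x)\,dx .
$$
This equals $\Per(\Omega)\mathcal B(k;f)$. Indeed, the binomial formula gives
$$
U_f(x,y)=\frac12\sum_{j=1}^{n-1}\frac n{j(n-j)}(x^j-y^j)(x^{n-j}-y^{n-j}),
$$
and Plancherel's theorem gives
$$
\iiint\frac{|F(\xi',s)-F(\xi',t)|^2}{(s-t)^2}\,ds\,dt\,d\xi'=(2\pi)^{d+1}\int|x_d|\,|\check F|^2dx,
$$
which we use in polarised form.
\end{proof}

We next truncate the symbol. For $M\ge2$ let $\tau_M$ be smooth and odd, with $0\le\tau_M'\le1$, such that $\tau_M(s)=s$ on $[0,M]$ and $\tau_M'(s)>0$ exactly when $|s|<M+1$. Put $a_M=\tau_M(\log|\xi|)$ and $a_\infty=\log|\xi|$. Let $A_M$ be the compression of $a_M$ to $L^2(\mu\Omega)$. For $E<\sup a_M$ define
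$$
D_M(E)=|\mu\Omega|\int(E-a_M)_+\db\xi-\Tr(E-A_M)_+ .
$$
By \eqref{scale}, $D_\infty(E)=\int_{-\infty}^{\lambda+E}(W-N)\,dt$.

Let $e_\xi=Pe^{ix\xi}$. For a finite rank operator $0\le\Pi\le P$, set $w_\Pi(\xi)=\la e_\xi,\Pi e_\xi\ra$ where $a_M\ge E$, and $w_\Pi(\xi)=\la e_\xi,(P-\Pi)e_\xi\ra$ where $a_M<E$. The variational principle for eigenvalue sums gives
\begin{equation}\label{var}
D_M(E)=\min_\Pi\mathcal J_M(\Pi),\qquad\mathcal J_M(\Pi)=\int|a_M-E|\,w_\Pi\db\xi .
\end{equation}
The minimum is attained at the spectral projection of $A_M$ below $E$. For $|E|<1$, $w_\Pi$ does not depend on $M$. Hence $D_L\le D_M\le D_\infty$ when $M\ge L+1$.

\begin{lem}\label{l:trunc}
Let $|E|<1$, $L\ge2$ and $M=3dL$. With $C$ independent of $E$, $L$ and $\mu$,
$$
D_\infty-D_M\le C(D_M-D_L)+Ce^{-L}\mu^{d-1}.
$$
\end{lem}

\begin{proof}
Let $\Pi$ be the minimising projection for $\mathcal J_M$. Let $\chi$ be the indicator function of $\{|\xi|\le e^{2L}\}$, and put $S=P\chi P$ and $Y=P-S$. We use the trial operator $\Pi'=S\Pi S$.

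Since $a_M-a_L\ge L-1$ for $|\xi|>e^{2L}$,
$$
(L-1)\Tr Y\Pi\le\mathcal J_M(\Pi)-\mathcal J_L(\Pi)\le D_M-D_L .
$$
The operator $A_M-E$ commutes with $\Pi$ and has norm at most $M+2$, and $0\le Y\le1$. Therefore
$$
\mathcal J_M(\Pi')-D_M=\Tr(A_M-E)(\Pi'-\Pi)\le3(M+2)\Tr Y\Pi\le C(D_M-D_L).
$$
It remains to bound $\mathcal J_\infty(\Pi')-\mathcal J_M(\Pi')$, which comes from the regions $|\xi|>e^M$ and $|\xi|<e^{-M}$. Let $b=|\widehat{1_{\mu\Omega}}|^2$. Averaging $\int|e^{iz\eta}-1|^2b\db\eta=2\omega_{\mu\Omega}(z)$ over $|z|<1/s$ gives
$$
\int\min(1,|\eta|^2/s^2)\,b(\eta)\,d\eta\le C\mu^{d-1}/s\qquad(s>0).
$$

For $|\xi|>e^M$ we have $w_{\Pi'}(\xi)\le\|\chi e_\xi\|^2=\int\chi(\eta)b(\eta-\xi)\db\eta$. This region thus contributes at most
$$
Ce^{2dL}\int_{|\eta|>e^M/2}\log(2e^{-M}|\eta|)\,b(\eta)\,d\eta\le Ce^{2dL-M}\mu^{d-1}.
$$

For $|\xi|<e^{-M}$ we have
$$
w_{\Pi'}(\xi)=\la e_\xi,(P-S^2)e_\xi\ra+\|(P-\Pi)Se_\xi\|^2\le4\|(1-\chi)e_\xi\|^2+2\|(P-\Pi)e_\xi\|^2 .
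$$
The first term on the right is at most $C\mu^{d-1}$. On the range of $P-\Pi$ we have $A_M\ge a_M(\xi)+1$. Since $|\nabla a_M|\le Ce^M$, it follows that
$$
\|(P-\Pi)e_\xi\|^2\le\int|a_M(\xi+\eta)-a_M(\xi)|^2b(\eta)\db\eta\le CM^2e^M\mu^{d-1}.
$$
So this region contributes at most $CM^3e^{-(d-1)M}\mu^{d-1}$. As $d\ge2$, both contributions are at most $Ce^{-L}\mu^{d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
(a) Put $n=d-1$. Let $0\le\phi\in C_c((-1,1))$ and $f(x)=\int\phi(E)(E-x)_+dE$. We first compute $\mathcal B(a_\infty;f)$. Substitute $(s,t)=|\xi'|(x,y)$ and use
$$
\int_{\R^n}f(\log|\xi'|+l)\,d\xi'=\frac{|B_n|}n\,e^{-nl}\int\phi(E)e^{nE}dE .
$$
After symmetrising in $x$ and $y$ we obtain
$$
\mathcal B(a_\infty;f)=\frac{|B_n|}{4n(2\pi)^{d+1}}\int\phi(E)e^{nE}dE\int_0^1\frac{K(n\tau,n-n\tau)}{\tau(1-\tau)}\,d\tau,
$$
where
$$
K(p,p')=\iint\frac{(\la x\ra^{-p}-\la y\ra^{-p})(\la x\ra^{-p'}-\la y\ra^{-p'})}{(x-y)^2}\,dxdy .
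$$
Insert $\la x\ra^{-p}=\Gamma(p/2)^{-1}\int_0^\infty\alpha^{p/2-1}e^{-\alpha}e^{-\alpha x^2}d\alpha$. For the Gaussians $e^{-\alpha x^2}$ and $e^{-\alpha'x^2}$, the double integral equals $4\pi\sqrt{\alpha\alpha'}/(\alpha+\alpha')$ by Plancherel's theorem. Hence
$$
K(p,p')=\frac{2\pi pp'}{p+p'}\,\frac{\Gamma(\frac{1+p}2)\Gamma(\frac{1+p'}2)}{\Gamma(\frac{2+p}2)\Gamma(\frac{2+p'}2)} .
$$
The $\tau$-integral is therefore $2\pi I_d$, and $\mathcal B(a_\infty;f)=n^{-1}\beta_d\int\phi(E)e^{nE}dE$.

For the function $(E-\cdot)_+$, the quantity $U(x,y)$ vanishes unless $E$ lies between $x$ and $y$. In that case it equals $\int_0^1\min\{|x-E|/\tau,\,|y-E|/(1-\tau)\}\,d\tau$. Thus $\mathcal B(a_M;f)\to\mathcal B(a_\infty;f)$ as $M\to\infty$, by dominated convergence.

The symbol $a_M$ is a constant plus a $C_c^\infty$ function, so Lemma \ref{l:widom} gives $\mu^{-n}\int\phi D_M\,dE\to\Per(\Omega)\mathcal B(a_M;f)$. Integrate the inequality of Lemma \ref{l:trunc} against $\phi$, let $\mu\to\infty$, and then let $L\to\infty$. Since $D_M\le D_\infty$, we find
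\begin{equation}\label{weak}
\lim_{\mu\to\infty}\mu^{-n}\int\phi D_\infty\,dE=\frac{\beta_d\Per(\Omega)}n\int\phi(E)e^{nE}dE .
\end{equation}

By Theorem \ref{t:main}, the function $R(\lambda)=e^{-n\lambda}(W(\lambda)-N(\lambda))$ is bounded on $\R$. Moreover, $\mu^{-n}D_\infty(E)=\int_{-\infty}^Ee^{nt}R(\lambda+t)\,dt$. By \eqref{weak}, every weak-$*$ limit point in $L^\infty(\R)$ of $R(\lambda+\cdot)$, as $\lambda\to\infty$, equals $\beta_d\Per(\Omega)$ on $(-1,1)$. Translates of limit points are again limit points. Hence $R(\lambda+\cdot)\to\beta_d\Per(\Omega)$ weak-$*$ on all of $\R$. Finally,
$$
\sum_j(\lambda-\lambda_j)_+^\gamma=\gamma\int_0^\infty t^{\gamma-1}N(\lambda-t)\,dt,
$$
and $t^{\gamma-1}e^{-nt}$ is integrable on $(0,\infty)$. This proves (a).

(b) Finite perimeter is sufficient by Theorem \ref{t:main}. Conversely, suppose that $N-W=O(e^{n\lambda})$. Formula \eqref{var} requires no assumption on the perimeter. For $|E|<3$, the functions $a_2-\tau_2(E)$ and $a_\infty-E$ have the same sign, and $|a_2-\tau_2(E)|\le|a_\infty-E|$. Hence, for large $\mu$,
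$$
D_2(\tau_2(E))\le D_\infty(E)\le C\mu^n .
$$
Put $c=\sup a_2$ and $k=c-a_2\in C_c^\infty$. By the identity in \eqref{hankel},
$$
\int|\check k(z)|^2\,\mu\,\omega_\Omega(z/\mu)\,dz=\mu^{-n}\Tr\bigl(Pk^2P-(PkP)^2\bigr)=2\mu^{-n}\int_{-c}^cD_2(E)\,dE\le C .
$$
By Fatou's lemma, $\liminf_{\mu\to\infty}\mu\,\omega_\Omega(z/\mu)<\infty$ for all $z$ in a set of positive measure. This set contains a basis of $\R^d$, and the derivatives of $1_\Omega$ in these directions are finite measures. So $\Per(\Omega)<\infty$.

If $N-W$ were $o(e^{n\lambda})$, the perimeter would thus be finite, and (a) would be contradicted because $\beta_d\Per(\Omega)>0$.
\end{proof}

\section{Appendix: Note on a weighted resolvent bound}

The estimate below is of the type studied in \cite{JMP}. We include a proof because the constant must be independent of the potentials, on which no smoothness is imposed.

\begin{lem}\label{l:res}
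Let $b$ be a real symbol, affine up to a term $b_0\in C_c^\infty(\R^d)$, with $e\cdot\nabla b\ge c>0$ for a unit vector $e$. Let $z_1,\dots,z_n$ and $h_1,\dots,h_{n-1}$ be bounded functions of $x$, with $\inf\im z_l>0$ and $|h_l|\le1$. Then
$$
\bigl\|\la x\ra^{-n}(b-z_n)^{-1}h_{n-1}\cdots h_1(b-z_1)^{-1}\la x\ra^{-n}\bigr\|\le C,
$$
where $C$ depends only on $b$, $e$ and $n$.
\end{lem}

\begin{proof}
Let $t=e\cdot x$. For $0\le l\le n$ and a small $\eta>0$, put
$$
w_l(t)=(1+\eta|t|)^{n-l}\quad(t\le0),\qquad w_l(t)=(1+\eta t)^{-l}\quad(t\ge0).
$$
Since $w_0\le C\la x\ra^n$ and $w_n\ge C^{-1}\la x\ra^{-n}$, it suffices to prove
\begin{equation}\label{step}
\|w_l\psi\|\le C\|w_{l-1}F\|,\qquad\psi=(b-z)^{-1}F,\quad1\le l\le n,
\end{equation}
whenever $z$ is bounded, $\inf\im z>0$, and $F$ belongs to all polynomially weighted $L^2$ spaces. Then $\psi$ belongs to these spaces too, because conjugation by $\la\eps x\ra^p$ changes $b$ by an operator of norm $O(\eps)$. This justifies the computation that follows.

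Let $m(t)=\int_t^\infty w_l^2$, so that $0\le m\le Cw_lw_{l-1}$. We have
$$
i[m,b]=w_l\,(e\cdot\nabla b+E)\,w_l,
$$
where $E$ has the kernel
$$
\Bigl(\frac{m(t')-m(t)}{(t-t')\,w_l(t)w_l(t')}-1\Bigr)(e\cdot\nabla b_0)^\vee(x-x'),\qquad t'=e\cdot x'.
$$
As $w_l(t)/w_l(t')\le(1+\eta|t-t'|)^n$, the bracket is at most $(1+\eta|x-x'|)^{2n}-1$ in modulus. By Schur's test we can fix $\eta$ so that $\|E\|\le c/2$. Then
$$
-2\im\la m\psi,F\ra=\la\psi,i[m,b]\psi\ra+2\int m\,\im z\,|\psi|^2\ge\frac c2\|w_l\psi\|^2 .
$$
The left side is at most $C\|w_l\psi\|\,\|w_{l-1}F\|$, which gives \eqref{step}.
\end{proof}

\end{document}
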